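\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{\mathrm{A}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\Lp}{\mathrm{L}}
\newcommand{\VN}{\mathrm{VN}}
\newcommand{\Cr}{\mathrm{C}^*_r}
\newcommand{\SA}{\mathrm{S}^1\!\mathrm{A}}
\newcommand{\fU}{\mathcal{U}}
\newcommand{\fX}{\mathcal{X}}
\newcommand{\fA}{\mathcal{A}}
\newcommand{\fC}{\mathcal{C}}
\newcommand{\fZ}{\mathcal{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cb}[1]{\|#1\|_{cb}}

\begin{document}

\title[Complemented Ideals]{Complemented Ideals in Fourier Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

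\begin{abstract}
Let $G$ be a locally compact abelian group, so that its Fourier algebra
$\A(G)$ is the group algebra $\Lp^1(\hat G)$. We determine the closed
ideals of $\A(G)$ which are complemented as Banach spaces. The problem
goes back to Newman, Rudin and Rosenthal, and to our knowledge it was
unsolved even for $G=\R^3$. The hull of a complemented ideal is known to
be a finite union of pieces of closed cosets. We attach to such a set
finitely many simplicial complexes, which record how the pieces meet at
arbitrarily small scales. We prove that the ideal is complemented exactly
when all of these complexes are rationally acyclic. In $\R^d$ this means
that small cycles in the hull bound small chains, uniformly. Obstructions
arise in every degree. The same criterion classifies the completely
complemented ideals of $\A(G)$ for every amenable group with small
invariant neighbourhoods.
\end{abstract}

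\maketitle

\section{Complemented Ideals}

\subsection{Notation}
Unless we say otherwise, $G$ is a locally compact group with small
invariant neighbourhoods, or [SIN]-group. This means that the family
$\fU$ of compact, symmetric, conjugation invariant neighbourhoods of $e$
is a neighbourhood base. We direct $\fU$ by reverse inclusion. Abelian,
compact and discrete groups are [SIN]-groups. The class consists of
unimodular groups and is closed under passing to closed subgroups. Haar
measure is denoted by $m$. Note that $UC=CU$ for $U\in\fU$ and
$C\subseteq G$.

We write $\A(G)$ and $\B(G)$ for the Fourier and Fourier--Stieltjes
algebras \cite{eymard}. The left regular representation $\lambda$
generates the reduced C*-algebra $\Cr(G)$ and the von Neumann algebra
$\VN(G)=\A(G)^*$. For closed $C\subseteq G$ put
\[
\I(C)=\{u\in\A(G):u|_C=0\},\qquad \A(C)=\A(G)/\I(C),
\]
and let $R_C:\A(G)\to\A(C)$ be the restriction map.

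For operator spaces we follow \cite{effrosruan}. We give $\A(G)$ its
predual structure and $\A(C)$ the quotient structure. For a closed
subgroup $H$, the quotient $\A(H)$ is completely isometrically the Fourier
algebra of $H$; see \cite{herz} and \cite[\S3.1]{fsw}. Multiplication by
$w\in\B(G)$ has completely bounded norm at most $\|w\|_\B$ on $\A(G)$. A
subspace is {\it (completely) complemented} if it is the range of a
(completely) bounded projection. If $G$ is abelian, then $\A(G)$ is a
maximal operator space and the two notions agree. The predual of a von
Neumann algebra is complemented in its bidual \cite[III.2.14]{takesaki},
and this property passes to complemented subspaces.

A {\it complex} on $[n]=\{1,\dots,n\}$ is a family $\Sigma$ of subsets of
$[n]$ which contains $\varnothing$ and is closed under taking subsets. For
$k\geq-1$, a {\it $k$-cochain} is a complex-valued function $z$ on the
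members of $\Sigma$ of cardinality $k+1$. Its coboundary is given by
\begin{equation}\label{eq:coboundary}
(\partial z)_S=\sum_{r=0}^{k+1}(-1)^rz_{S\setminus\{i_r\}},\qquad
S=\{i_0<\dots<i_{k+1}\}.
\end{equation}
We call $\Sigma$ {\it acyclic} if every $k$-cocycle with $k\geq0$ is a
coboundary. Equivalently, its reduced rational homology vanishes in all
degrees $k\geq 0$. A {\it simplex}, that is, the family of all subsets of
some $J\subseteq[n]$, is acyclic. This includes the case $J=\varnothing$.

\subsection{Cells and limit nerves}\label{ssec:nerves}
A {\it cell} is a set
\[
C=D\setminus(D_1\cup\dots\cup D_r),\qquad r\geq0,
\]
where $D$ is a coset of a closed subgroup and the $D_j$ are relatively open
cosets in $D$. Cells are closed and may be empty. The intersection of two
cells is a cell. We let $\Omega_c(G)$ be the family of finite unions of
cells. For amenable $G$ these are precisely the closed sets in the Boolean
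ring generated by all cosets \cite{gilbert,schreiber,forrest90}.

Fix cells $C_1,\dots,C_n$. Put $C_S=\bigcap_{i\in S}C_i$, with
$C_\varnothing=G$. The {\it nerve} at $x\in G$ and at scale $U\in\fU$ is
the complex
\[
N(x,U)=\{S\subseteq[n]:xU\cap C_S\neq\varnothing\}
=\{S\subseteq[n]:x\in C_SU\}.
\]
It decreases as $U$ shrinks. We call $\Sigma$ a {\it limit nerve} if there
is $U\in\fU$ such that, for every $V\in\fU$ with $V\subseteq U$, some
$x_V\in G$ satisfies
\begin{equation}\label{eq:limitnerve}
N(x_V,V)=N(x_V,U)=\Sigma .
\end{equation}
If this holds for $U$, then it holds for every smaller member of $\fU$.
In $\R^d$ it says that there is a sequence $(x_k)$ for which
$\mathrm{dist}(x_k,C_S)$ tends to $0$ when $S\in\Sigma$, and is bounded
away from $0$ when $S\notin\Sigma$.

Here are some examples.

{\bf (i)} If $G$ is discrete or compact, every limit nerve is a simplex.
In the discrete case take $U=\{e\}$. In the compact case a cluster point
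of $(x_V)$ lies in $C_i$ for every vertex $i$ of $\Sigma$.

{\bf (ii)} Let $G$ be abelian and $\sigma$-compact, and let
$C_i=g_i+H_i$. Suppose that each map $G\to\prod_{i\in S}G/H_i$ has closed
range. By the open mapping theorem, a net which approaches every $C_i$
with $i\in S$ also approaches $C_S$. So every limit nerve is a simplex.
This applies to any finite family of affine subspaces of $\R^d$.

{\bf (iii)} The cells $\Z$ and $\sqrt2\,\Z$ in $\R$ have a limit nerve
consisting of two vertices and no edge. It is not acyclic.

{\bf (iv)} In $\R^3$ take $C_1=\Z\times\R\times\{0\}$,
$C_2=\sqrt2\,\Z\times\{0\}\times\R$ and $C_3=\R\times\{0\}\times\{0\}$.
The pair $C_1,C_2$ has the disconnected limit nerve of (iii). For the
triple, the only limit nerve other than a simplex is the path with edges
$\{1,3\}$ and $\{3,2\}$, which is acyclic.

\begin{lemma}\label{lem:gap}
Suppose that every limit nerve is acyclic, and let $U\in\fU$. Then every
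sufficiently small $V\in\fU$ has the following property: whenever
$N(x,V)=N(x,U)$, this complex is acyclic.
\end{lemma}

\begin{proof}
For each of the finitely many non-acyclic complexes $\Sigma$ on $[n]$ there
is $V_\Sigma\subseteq U$ for which no $x$ satisfies
$N(x,V_\Sigma)=N(x,U)=\Sigma$. Take $V\subseteq U$ inside all the
$V_\Sigma$, and note that
$N(x,V)\subseteq N(x,V_\Sigma)\subseteq N(x,U)$.
\end{proof}

\subsection{The classification}
Newman \cite{newman} proved that the Hardy space $\mathrm H^1$ is not
complemented in $\Lp^1(\mathbb T)$. Rudin \cite{rudin} then showed that,
for discrete abelian $G$, an ideal of $\A(G)$ is complemented exactly when
its hull is in the coset ring. For general abelian $G$, the work of
Rosenthal \cite{rosenthal}, Gilbert \cite{gilbert} and Schreiber
\cite{schreiber} shows that a complemented ideal must be $\I(E)$ with
$E\in\Omega_c(G)$. This is not sufficient, as the set in example (iii)
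shows. The problem was solved for $\R$ by Alspach and Matheson \cite{am},
and for $\R^2$ by Alspach \cite{alspach}. Alspach, Matheson and Rosenblatt
\cite{amr} gave an inductive method for building projections on general
abelian groups, and found phenomena such as that in (iv). We know of no
earlier classification for $\R^3$.

The non-abelian problem was taken up by Forrest
\cite{forrest90,forrest92} and Wood \cite{wood}. Wood settled the
completely bounded version for discrete amenable groups. He also proved
that, for any amenable $G$, a completely complemented ideal of $\A(G)$ has
a bounded approximate identity. By Forrest, Kaniuth, Lau and Spronk
\cite{fkls}, the closed ideals with bounded approximate identities are
then exactly the ideals $\I(E)$ with $E\in\Omega_c(G)$. What remains is to
decide which of these are complemented.

\begin{theorem}\label{theo:main}
Let $G$ be a [SIN]-group, and let $E$ be the union of cells
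$C_1,\dots,C_n$. The following are equivalent:

{\bf (i)} $\I(E)$ is completely complemented in $\A(G)$;

{\bf (ii)} $\I(E)$ is complemented in $\A(G)$;

{\bf (iii)} $\I(E)$ is complemented in its bidual;

{\bf (iv)} every limit nerve of $C_1,\dots,C_n$ is acyclic.
\end{theorem}

In particular, (iv) does not depend on how $E$ is divided into cells. The
implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are clear, and the
other two are proved in Section \ref{sec:complex}. Together with the
results of \cite{wood,fkls} just quoted, the theorem gives the
classification.

\begin{corollary}\label{cor:main}
Let $G$ be an amenable [SIN]-group. A closed ideal of $\A(G)$ is completely
complemented if and only if it equals $\I(E)$, where $E$ is a finite union
of cells all of whose limit nerves are acyclic. If $G$ is abelian, these
are exactly the complemented closed ideals of $\A(G)\cong\Lp^1(\hat G)$.
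\end{corollary}

\section{Indicators and Extension Operators}

In this section we treat one cell at a time. We begin with a consequence
of Akemann's theorem: a bounded net in a von Neumann algebra which tends to
$0$ strong* does so uniformly on weakly compact subsets of the predual
(\cite{akemann}, or \cite[III.5.7]{takesaki}).

\begin{lemma}\label{lem:equi}
If $\mathcal K\subset\A(G)$ is relatively weakly compact, then
\[
\lim_{s\to e}\,\sup\{|v(xs)-v(x)|:v\in\mathcal K,\ x\in G\}=0 .
\]
\end{lemma}

\begin{proof}
Let $s_\alpha\to e$, let $x_\alpha\in G$ be arbitrary, and put
$b_\alpha=\lambda(x_\alpha)(\lambda(s_\alpha)-1)$. Then $b_\alpha\to0$
strongly. The same is true of
$b_\alpha^*=\lambda(x_\alpha^{-1})(\lambda(x_\alpha s_\alpha^{-1}x_\alpha^{-1})-1)$,
since $x_\alpha s_\alpha^{-1}x_\alpha^{-1}\to e$ in a [SIN]-group. Hence
$\langle b_\alpha,v\rangle\to0$ uniformly for $v\in\mathcal K$.
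\end{proof}

\subsection{Smooth maps}
For $a\in\VN(G)$ define $\tau_a$ on $\A(G)$ by
$\langle b,\tau_au\rangle=\langle ab,u\rangle$. Then
$\cb{\tau_a}\leq\|a\|$. We write $\tau_s$ for $\tau_{\lambda(s)}$, so that
$\tau_su(x)=u(sx)$. A completely bounded map $T$ from an operator space
$\fX$ to $\A(G)$ will be called {\it smooth} if
\[
\lim_{s\to e}\cb{\tau_sT-T}=0 .
\]
The smooth maps form a closed subspace of the completely bounded maps.
Smoothness is preserved by composition on the right with completely
bounded maps, and by composition on the left with translations. It is also
preserved by multiplication by $w\in\B(G)$, because
\[
\tau_s(wT)-wT=w(s\,\cdot)(\tau_sT-T)+(w(s\,\cdot)-w)T
\]
and translation is continuous on $\B(G)$. A single function, regarded as a
map from $\mathbb C$, is smooth.

For $U\in\fU$ let $a_U=\lambda(1_U)/m(U)$. This is a central self-adjoint
contraction in $\Cr(G)$. If $T$ is smooth, then
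\begin{equation}\label{eq:mollify}
\cb{\tau_{a_U}T-T}\leq\sup_{s\in U}\cb{\tau_sT-T}
\overset{U}{\longrightarrow}0 .
\end{equation}
We shall also use that $s\mapsto\lambda(s)a$ is norm continuous for every
$a\in\Cr(G)$.

\subsection{A uniform synthesis theorem}
Approximate indicators for subgroups were introduced in \cite{ars}, and
they underlie the restriction theorem of \cite{fsw}. We need indicators
which converge in completely bounded norm on smooth maps. The construction
adapts the use of induced representations in \cite{herz}.

\begin{theorem}\label{theo:synthesis}
Let $C$ be a cell.

{\bf (i)} There is a bounded family $(\phi_{C,U})_{U\in\fU}$ in $\B(G)$
such that each $\phi_{C,U}$ vanishes off $CU$ and equals $1$ on $CV$ for
some $V\in\fU$.

{\bf (ii)} Let $T:\fX\to\A(G)$ be smooth with range in $\I(C)$, and let
$\eps>0$. Then there is $V\in\fU$ such that
$\cb{wT}\leq\eps\|w\|_\B$ for every $w\in\B(G)$ which vanishes off $CV$.
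\end{theorem}

\begin{proof}
We construct a family as in (i) such that
\begin{equation}\label{eq:kill}
\lim_U\cb{\phi_{C,U}T}=0
\end{equation}
for every $T$ as in (ii). This implies (ii), since $w=w\phi_{C,U}$ when $w$
vanishes off a set on which $\phi_{C,U}=1$.

First let $C=H$ be a closed subgroup. Let $q:G\to G/H$ be the quotient
map, $\mu$ an invariant measure on $G/H$, and $\pi$ the representation of
$G$ on $\Lp^2(G/H)$. Given $U$, choose a continuous $\beta\geq0$ supported
in $U$ with $\beta(e)>0$. On the open set
$O=\{xH:\int_H\beta(xh)\,dh>0\}$ define
\[
W(xH)=\Bigl(\int_H\beta(xh)\,dh\Bigr)^{-1}\int_H\beta(xh)\lambda(xh)\,dh .
\]
The function $W$ is strongly continuous, and $W(y)$ is an average of
operators $\lambda(s)$ with $s\in U$ and $q(s)=y$.

Choose $V\in\fU$ with $V^3\subseteq U$ and $q(V^2)\subseteq O$. By
regularity of $\mu$ there is $V'\subseteq V$ in $\fU$ with
$\mu(q(V'V))\leq4\mu(q(V))$. Put
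\[
\xi=\frac{1_{q(V)}}{\mu(q(V))},\qquad \eta=1_{q(V'V)},\qquad
\phi(x)=\langle\pi(x)\xi|\eta\rangle .
\]
Then $\|\phi\|_\B\leq\|\xi\|_2\|\eta\|_2\leq2$. Since $V$ is invariant,
$\phi=1$ on $V'H$, and $\phi=0$ off $V'VHV\subseteq HU$. We take
$\phi_{H,U}=\phi$.

By Fell's absorption principle, $\lambda(x)\mapsto\pi(x)\otimes\lambda(x)$
extends to a normal $*$-representation $\Delta$ of $\VN(G)$ on
$\Lp^2(G/H;\Lp^2(G))$. For $\zeta\in\{\xi,\eta\}$ define operators from
$\Lp^2(G)$ into this space by
\[
J_\zeta f(y)=\zeta(y)f,\qquad W_\zeta f(y)=\zeta(y)W(y)f .
\]
Both have norm at most $\|\zeta\|_2$. We have
$J_\eta^*\Delta(\lambda(x))J_\xi=\phi(x)\lambda(x)$. So
$b\mapsto J_\eta^*\Delta(b)J_\xi$ is the adjoint of the operator $M_\phi$
of multiplication by $\phi$. On the other hand,
\[
W_\eta^*\Delta(\lambda(x))W_\xi
=\int_{G/H}\eta(y)\xi(x^{-1}y)\,W(y)^*\lambda(x)W(x^{-1}y)\,d\mu(y).
\]
If $q(s)=y$ and $q(t)=x^{-1}y$, then $s^{-1}xt\in H$. The integral
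therefore lies in the weak* closed span of $\lambda(H)$. Hence
$b\mapsto W_\eta^*\Delta(b)W_\xi$ is the adjoint of a map $\Theta$ on
$\A(G)$ which annihilates $\I(H)$, and $\cb{\Theta}\leq2$.

Fix $U_1\in\fU$. Let $a=a_{U_1}$ and
$\delta_U=\sup_{s\in U}\|\lambda(s)a-a\|$. Then
$\|(W_\zeta-J_\zeta)a\|\leq\delta_U\|\zeta\|_2$. As $a$ is central and
self-adjoint,
\begin{multline*}
a\bigl(W_\eta^*\Delta(b)W_\xi-J_\eta^*\Delta(b)J_\xi\bigr)\\
=\bigl((W_\eta-J_\eta)a\bigr)^*\Delta(b)W_\xi
+J_\eta^*\Delta(b)(W_\xi-J_\xi)a .
\end{multline*}
Thus $\cb{(\Theta-M_\phi)\tau_a}\leq4\delta_U$. Since $\Theta T=0$, we get
\[
\cb{\phi T}=\cb{(\Theta-M_\phi)T}\leq4\cb{T-\tau_aT}+4\delta_U\cb{T}.
\]
The first term is small for small $U_1$, by \eqref{eq:mollify}. For fixed
$U_1$ we have $\lim_U\delta_U=0$. This proves \eqref{eq:kill} for
subgroups, and translation gives it for closed cosets.

Now let $C=D\setminus\bigcup_jD_j$. As the $D_j$ are relatively open
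cosets, there is $U_0\in\fU$ with $D_jU_0^2\cap D=D_j$ for all $j$. The
function
\begin{equation}\label{eq:psi}
\psi=\prod_j(1-\phi_{D_j,U_0})\in\B(G)
\end{equation}
equals $1$ on $CU_0$. It vanishes on $\bigcup_jD_jV_0$ for some
$V_0\subseteq U_0$ in $\fU$. Hence
$\phi_{C,U}=\psi\,\phi_{D,U\cap V_0}$ satisfies (i). Since
$\psi|_D=1_C$, the smooth map $\psi T$ has range in $\I(D)$. So
\eqref{eq:kill} follows from the case of a coset.
\end{proof}

\subsection{An extension theorem}
We first split $\VN(G)$ into bands of bounded frequency. For abelian $G$
the next lemma amounts to a locally finite partition of $\hat G$ into
relatively compact Borel sets.

\begin{lemma}\label{lem:bands}
There is a family $(p_j)$ of mutually orthogonal central projections in
$\VN(G)$, with sum $1$, such that

{\bf (i)} $\lim_{s\to e}\|(\lambda(s)-1)p_j\|=0$ for each $j$, and

{\bf (ii)} for each $a\in\Cr(G)$, the function $j\mapsto\|ap_j\|$ vanishes
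at infinity.
\end{lemma}

\begin{proof}
Choose $U_k\in\fU$ with $U_{k+1}^2\subseteq U_k$. Then $K=\bigcap_kU_k$ is
a compact normal subgroup and $G/K$ is metrizable. The $G$-conjugates of an
irreducible character of $K$ are equicontinuous, and any two are equal or
orthogonal. So each $G$-orbit $\omega$ in $\hat K$ is finite. Let
$z_\omega$ be the sum of the isotypic projections of $\lambda|_K$ belonging
to $\omega$. These are mutually orthogonal central projections with sum
$1$, and they multiply $\Cr(G)$ into itself. By the Peter--Weyl theorem,
$K$-finite functions are dense in $\Lp^1(G)$. Hence
$\omega\mapsto\|az_\omega\|$ vanishes at infinity for each $a\in\Cr(G)$.

Fix $\omega$. The representation $z_\omega\lambda$ is trivial on the normal
subgroup $K_\omega=\bigcap_{\pi\in\omega}\ker\pi$. Both $K/K_\omega$ and
$G/K$ are metrizable, so $G/K_\omega$ is metrizable. Choose $V_k\in\fU$
whose images form a decreasing neighbourhood base in $G/K_\omega$, and put
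$a_k=z_\omega a_{V_k}$. Then $aa_k\to az_\omega$ in norm for all
$a\in\Cr(G)$.

Let $c=\sum_{k\geq1}2^{-k}a_k^2$, a central positive contraction in
$\Cr(G)$. Its support projection is $z_\omega$. For $l\geq0$ let
$p_{\omega,l}$ be its spectral projection for $(2^{-l-1},2^{-l}]$. Then
$p_{\omega,l}\in c\,\VN(G)$, which gives (i). Also
$\|a_kp_{\omega,l}\|^2\leq2^{k-l}$, so $\lim_l\|ap_{\omega,l}\|=0$ for
every $a\in\Cr(G)$. Thus the family $(p_{\omega,l})_{\omega,l}$ satisfies
(ii).
\end{proof}

Cowling and Rodway \cite{cowlingrodway} proved that $\B(G)|_H=\B(H)$ for
closed subgroups of [SIN]-groups. We apply their kind of convolution
extension to each band separately. Recall that a uniformly completely
bounded family of maps $b_j$ on operator spaces $\fX_j$ defines a
completely bounded map $\bigoplus_jb_j$ on the $\ell^1$-direct sum.

\begin{theorem}\label{theo:extension}
Let $C$ be a cell. There are operator spaces $\fX_j$, smooth maps
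$\sigma_j:\fX_j\to\A(G)$ with $\cb{\sigma_j}\leq2$, and a completely
bounded map $\iota$ from $\A(C)$ to the $\ell^1$-direct sum of the $\fX_j$,
with the following properties. For a uniformly completely bounded family
$b_j:\fX_j\to\A(G)$, write $[b_j]=(\bigoplus_jb_j)\iota$. Then

{\bf (i)} $R_C[\sigma_j]=\id_{\A(C)}$, and

{\bf (ii)} if every $b_j$ is smooth, then $[b_j]R_CT$ is smooth for every
smooth map $T$ into $\A(G)$.
\end{theorem}

\begin{proof}
After a translation we may suppose that the coset $D$ in the definition of
$C$ is a subgroup $H$. Apply Lemma \ref{lem:bands} to $H$ and put
$\fX_j=\tau_{p_j}\A(H)$. Then $\A(H)$ is the $\ell^1$-direct sum of the
$\fX_j$. With $\psi$ as in \eqref{eq:psi}, the map $u\mapsto R_H(\psi u)$
annihilates $\I(C)$. We let $\iota:\A(C)\to\A(H)$ be the map it induces,
which is extension by zero.

Fix $j$. Choose $V\in\fU$ such that
$\|(\lambda_H(t)-1)p_j\|\leq\frac12$ for $t\in V^4\cap H$. Let $f$ be the
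positive multiple of $1_V*1_V$ for which $k=f*f$ satisfies
$\int_Hk(t)\,dt=1$. For $\xi\in\mathrm C_c(H)$ put
\[
J\xi(x)=\int_Hf(xh^{-1})\xi(h)\,dh .
\]
Since $f$ is symmetric and conjugation invariant, Fubini's theorem gives
\begin{equation}\label{eq:J}
\langle\lambda(x)J\xi|J\eta\rangle
=\int_Hk(xt^{-1})\langle\lambda_H(t)\xi|\eta\rangle\,dt .
\end{equation}
Taking $x=e$, we see that $J$ extends to a contraction
$\Lp^2(H)\to\Lp^2(G)$. By \eqref{eq:J}, the map $b\mapsto J^*bJ$ sends
$\VN(G)$ into $\VN(H)$. It is the adjoint of the complete contraction
\[
F:\A(H)\to\A(G),\qquad Fv(x)=\int_Hk(xt^{-1})v(t)\,dt .
\]
The same calculation shows that the operator $J_0$, defined with $1_V$ in
place of $f$, is bounded. As $J$ is a multiple of $\lambda(1_V)J_0$, we
have $\|\lambda(s)J-J\|\to0$ as $s\to e$. Hence $F$ is smooth.

Now $R_HF=\tau_a$, where $a=\int_Hk(t)\lambda_H(t^{-1})\,dt$, and
$\|(a-1)p_j\|\leq\frac12$. So $\tau_a$ is invertible on $\fX_j$, and the
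inverse has completely bounded norm at most $2$. Put
$\sigma_j=F(\tau_a|_{\fX_j})^{-1}$. Then $R_H\sigma_j$ is the identity on
$\fX_j$, and (i) follows.

For (ii), the map $T'=\iota R_CT=R_H(\psi T)$ is smooth as a map into
$\A(H)$. Apply \eqref{eq:mollify} and Lemma \ref{lem:bands}(ii) to $H$.
They show that $T'$ is the limit, in completely bounded norm, of the finite
sums $\sum_{j\in Q}\tau_{p_j}T'$. Hence $[b_j]R_CT$ is the limit of the
smooth maps $\sum_{j\in Q}b_j\tau_{p_j}T'$.
\end{proof}

\section{The Restriction Complex}\label{sec:complex}

Fix cells $C_1,\dots,C_n$ with union $E$. For $k\geq-1$ form the finite
$\ell^1$-direct sums
\[
\fA^k=\bigoplus_{|S|=k+1}\A(G),\qquad
\fC^k=\bigoplus_{|S|=k+1}\A(C_S),
\]
which vanish for $k\geq n$. Let $R:\fA^k\to\fC^k$ be coordinatewise
restriction. Formula \eqref{eq:coboundary} defines
$\partial:\fA^k\to\fA^{k+1}$. It induces a completely bounded map
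$d:\fC^k\to\fC^{k+1}$ with $dR=R\partial$ and $d^2=0$. Let $\fZ^k$ be the
kernel of $d$ in $\fC^k$. Note that
\[
\fA^{-1}=\fC^{-1}=\A(G),\qquad \fZ^{-1}=\I(E).
\]
We shall see that $\I(E)$ is complemented exactly when the whole complex
splits.

A map into $\fA^k$ is called smooth if its coordinates are. Applying
Theorem \ref{theo:extension} to each summand of $\fC^k$, we obtain the same
statement with $\fC^k$ and $R$ in place of $\A(C)$ and $R_C$. The
$\sigma_j$ now take values in $\fA^k$, and the $b_j$ may take values in any
$\fA^l$. In particular $R$ has the completely bounded right inverse
$\ell=[\sigma_j]$.

\subsection{Partitions of unity}
For each acyclic complex $\Sigma$ on $[n]$, fix linear maps $h_\Sigma$ from
$k$-cochains to $(k-1)$-cochains of $\Sigma$ such that
$\partial h_\Sigma+h_\Sigma\partial=\id$ in all degrees $k\geq0$.

By a {\it partition} we mean a family $w=(w_\Sigma)$ in $\B(G)$, indexed by
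the acyclic complexes on $[n]$, such that
\[
\sum_\Sigma w_\Sigma=1,\qquad\text{and}\qquad
w_\Sigma|_{C_S}=0\ \text{ whenever }S\notin\Sigma .
\]
For $k\geq0$, a partition defines $\Lambda_w:\fA^k\to\fA^{k-1}$ by
\[
(\Lambda_wc)_{S}(x)=\sum_{\Sigma\ni S}w_\Sigma(x)
\bigl(h_\Sigma(c(x)|_\Sigma)\bigr)_{S}.
\]
Each coordinate of $\Lambda_wc$ is a linear combination of the products
$w_\Sigma c_{S'}$ with $S'\in\Sigma$, and the coefficients do not depend on
$w$ or $c$. In particular $\Lambda_w$ preserves smoothness, and
$\cb{\Lambda_w}$ is at most a constant times $\max_\Sigma\|w_\Sigma\|_\B$.

\begin{lemma}\label{lem:homotopy}
For any partition $w$ and any $k\geq0$ we have
$R(\partial\Lambda_w+\Lambda_w\partial)=R$ on $\fA^k$.
\end{lemma}

\begin{proof}
Let $|S|=k+1$ and $x\in C_S$. If $w_\Sigma(x)\neq0$, then $\Sigma$ contains
$S$ and hence all subsets of $S$. Restriction of cochains to $\Sigma$
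commutes with $\partial$. Therefore
\[
(\partial\Lambda_wc+\Lambda_w\partial c)_S(x)
=\sum_{\Sigma\ni S}w_\Sigma(x)
\bigl((\partial h_\Sigma+h_\Sigma\partial)(c(x)|_\Sigma)\bigr)_S=c_S(x).
\qedhere
\]
\end{proof}

The hypothesis on limit nerves enters through the next lemma.

\begin{lemma}\label{lem:partition}
Suppose that every limit nerve is acyclic. There is a constant $M$ such
that, for every $U\in\fU$, some partition $w$ satisfies
$\|w_\Sigma\|_\B\leq M$ for all $\Sigma$, and
\[
w_\Sigma=0\text{ off }C_SU\quad\text{whenever }S\in\Sigma .
\]
\end{lemma}

\begin{proof}
Put $U_1=U$. Given $U_l$, let $\phi_S^l=\phi_{C_S,U_l}$ be as in Theorem
\ref{theo:synthesis}. Choose $U_{l+1}\subseteq U_l$ so small that
$\phi^l_S=1$ on $C_SU_{l+1}$ for all $S$, and that Lemma \ref{lem:gap}
holds for the pair $U_l,U_{l+1}$. For $1\leq l\leq2^n$ and acyclic $\Sigma$
put
\[
e_{l,\Sigma}=\prod_{S\in\Sigma}\phi_S^l\prod_{S\notin\Sigma}(1-\phi^l_S).
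\]
This function vanishes on $C_S$ if $S\notin\Sigma$, and off $C_SU$ if
$S\in\Sigma$.

Let $x\in G$. The complexes $N(x,U_l)$ decrease with $l$, and each has
between $1$ and $2^n$ members. So $N(x,U_l)=N(x,U_{l+1})$ for some
$l\leq2^n$. Call this complex $\Sigma$; it is acyclic by the choice of
$U_{l+1}$. Then $\phi^l_S(x)=1$ for $S\in\Sigma$ and $\phi^l_S(x)=0$ for
$S\notin\Sigma$. Hence $e_{l,\Sigma}(x)=1$.

List the functions $e_{l,\Sigma}$ as $e_1,\dots,e_r$. We have shown that
$\prod_j(1-e_j)=0$, that is,
\[
1=\sum_{j=1}^re_j\prod_{i<j}(1-e_i).
\]
Let $w_\Sigma$ be the sum of those terms whose leading factor $e_j$ belongs
to $\Sigma$. The number $r$ depends only on $n$, and the norms of the
$\phi^l_S$ are bounded independently of $U$. This gives $M$.
\end{proof}

\subsection{Construction of the projection}

\begin{lemma}\label{lem:solve}
Suppose that every limit nerve is acyclic. There is a constant $M'$ with
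the following property. If $k\geq0$ and $c:\fX\to\fA^k$ is smooth with
$dRc=0$, then there is a smooth $b:\fX\to\fA^{k-1}$ such that
\[
dRb=Rc\qquad\text{and}\qquad\cb{b}\leq M'\cb{c}.
\]
\end{lemma}

\begin{proof}
We may suppose that $c\neq0$. Each coordinate $(\partial c)_S$ is smooth
and has range in $\I(C_S)$. Let $w$ be given by Lemma \ref{lem:partition}.
By Theorem \ref{theo:synthesis}(ii), if $U$ is small enough then all the
norms $\cb{w_\Sigma(\partial c)_S}$ with $S\in\Sigma$ are as small as we
wish. So we can arrange that $c_1=\Lambda_w\partial c$ satisfies
$\cb{c_1}\leq\frac12\cb{c}$. Put $b_0=\Lambda_wc$. Then
$\cb{b_0}\leq M_0\cb{c}$, where $M_0$ depends only on the cells. Both $b_0$
and $c_1$ are smooth, and Lemma \ref{lem:homotopy} gives
\[
Rc=dRb_0+Rc_1 .
\]
In particular $dRc_1=0$, so the step can be repeated with $c_1$.
Continuing, we obtain smooth maps $b_r$ with
$\cb{b_r}\leq2^{-r}M_0\cb{c}$. Their sum $b$ has the required properties.
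\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}, {\rm(iv)$\Rightarrow$(i)}]
By downward induction on $k=n,\dots,0$, we construct completely bounded
maps $t^k:\fC^k\to\fA^{k-1}$ such that

{\bf (a)} $dRt^k$ is the identity on $\fZ^k$, and

{\bf (b)} $t^kRT$ is smooth for every smooth map $T$ into $\fA^k$.

\noindent Take $t^n=0$. Suppose that $t^{k+1}$ has been found, where
$k\geq0$. Let $\sigma_j:\fX_j\to\fA^k$ be the maps which Theorem
\ref{theo:extension} provides for $\fC^k$, and put
\[
c_j=\sigma_j-t^{k+1}R\partial\sigma_j:\fX_j\to\fA^k .
\]
These maps are uniformly completely bounded, and they are smooth by (b).
The map $dR\sigma_j$ takes values in $\fZ^{k+1}$, so (a) gives
$dRc_j=0$. Lemma \ref{lem:solve} now yields smooth, uniformly completely
bounded maps $b_j:\fX_j\to\fA^{k-1}$ with $dRb_j=Rc_j$. Put $t^k=[b_j]$.
Then (b) holds by Theorem \ref{theo:extension}(ii). Moreover
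\[
dRt^k=R[c_j]=(\id-Rt^{k+1}d)R[\sigma_j]=\id-Rt^{k+1}d ,
\]
which gives (a).

In degree $-1$ the map $R$ is the identity, so $dt^0d=d$ on $\A(G)$. Hence
$\id-t^0d$ is a completely bounded projection of $\A(G)$ onto
$\fZ^{-1}=\I(E)$.
\end{proof}

\subsection{The obstruction}
The next lemma needs no hypothesis on the nerves. For abelian groups, part
(i) in degree $0$ is closely related to Kepert's description of the ranges
of group algebra homomorphisms \cite{kepert}. Part (ii) is the argument
behind Lindenstrauss's lifting principle \cite{lindenstrauss}.

\begin{lemma}\label{lem:exact}
{\bf (i)} $d\fC^{k-1}=\fZ^k$ for all $k\geq0$.

{\bf (ii)} Let $k\geq-1$. If $\fZ^k$ is complemented in its bidual, then it
is complemented in $\fC^k$.
\end{lemma}

\begin{proof}
For $U\in\fU$ define a partition $w^U$ as follows. To the simplex on
$J\subseteq[n]$ assign
\[
w^U_J=\prod_{i\in J}\phi_{C_i,U}\prod_{i\notin J}(1-\phi_{C_i,U}),
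\]
and to every other acyclic complex assign $0$. These functions are bounded
in norm independently of $U$. We claim that
\begin{equation}\label{eq:pointwise}
\lim_U\|w^U_Ju\|_\A=0\qquad
\text{if }\varnothing\neq S\subseteq J\text{ and }u\in\I(C_S).
\end{equation}
By Theorem \ref{theo:synthesis}, $u$ is approximated by functions
$(1-\phi_{C_S,V})u$. It is therefore approximated by functions
$(1-\phi_{C_S,V})u'$ with $u'$ compactly supported. So we may suppose that
the support of $u$ is compact and disjoint from $C_S$. The closed sets
$\bigcap_{i\in S}C_iU$ decrease to $C_S$, and hence eventually miss that
support. Then $w^U_Ju=0$, which proves \eqref{eq:pointwise}.

For $k\geq0$ let $h_U=R\Lambda_{w^U}\ell:\fC^k\to\fC^{k-1}$. These maps are
uniformly bounded. If $c\in\fZ^k$, then $(\partial\ell c)_S\in\I(C_S)$ for
all $S$. Lemma \ref{lem:homotopy} and \eqref{eq:pointwise} give
\begin{equation}\label{eq:approx}
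c-dh_Uc=R\Lambda_{w^U}\partial\ell c\overset{U}{\longrightarrow}0 .
\end{equation}
The left side again lies in $\fZ^k$, so (i) follows by successive
approximation.

For (ii), consider $P_U=\id-h_Ud$ on $\fC^k$. It is the identity on
$\fZ^k$. By \eqref{eq:approx}, $dP_Uc\to0$ for each $c\in\fC^k$. By (i),
$d$ has closed range, so $\mathrm{dist}(P_Uc,\fZ^k)\to0$. A pointwise weak*
cluster point of $(P_U)$ is therefore a bounded map
$\fC^k\to(\fZ^k)^{\perp\perp}\cong(\fZ^k)^{**}$ which fixes $\fZ^k$.
Composing it with a projection of $(\fZ^k)^{**}$ onto $\fZ^k$ finishes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}, {\rm(iii)$\Rightarrow$(iv)}]
We first show that the complex splits. Suppose that $\fZ^k$ is complemented
in its bidual, as is assumed for $k=-1$. By Lemma \ref{lem:exact} it is
complemented in $\fC^k$, and $d:\fC^k\to\fZ^{k+1}$ has a bounded linear
right inverse. Composing this inverse with $\ell$, we find that
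$\fZ^{k+1}$ is isomorphic to a complemented subspace of $\fA^k$. As $\fA^k$
is the predual of a von Neumann algebra, $\fZ^{k+1}$ is complemented in its
bidual. By induction, for every $k\geq0$ there is a bounded linear map
\[
t:\fZ^k\to\fA^{k-1}\qquad\text{with}\qquad R\partial t=\id .
\]

Let $\Sigma$ be a limit nerve, with $U$ and $x_V$ as in
\eqref{eq:limitnerve}. Let $z$ be a $k$-cocycle of $\Sigma$, where
$k\geq0$, and put $z_S=0$ for $S\notin\Sigma$. Choose $u\in\A(G)$ which
vanishes off $U$ and equals $1$ on some $V_0\in\fU$. Put
$u_V=u(x_V^{-1}\,\cdot)$ and
\[
c_V=(z_S\,u_V|_{C_S})_{|S|=k+1}\in\fC^k .
\]
Then $(dc_V)_S=(\partial z)_S\,u_V|_{C_S}$. The first factor vanishes if
$S\in\Sigma$. The second vanishes if $S\notin\Sigma$, because then $x_VU$
misses $C_S$. Thus $c_V\in\fZ^k$.

Write $u=\langle\lambda(\cdot)\xi|\eta\rangle$, so that
$u_V=\langle\lambda(\cdot)\xi|\lambda(x_V)\eta\rangle$. The set $\{u_V\}$
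is then the image of a bounded subset of a Hilbert space under a bounded
conjugate-linear map, and so it is relatively weakly compact. The same is
therefore true of $\{c_V\}$, and of the set of elements $b_V=tc_V$.

Let $S\in\Sigma$ with $|S|=k+1$, and let $V\subseteq V_0$. Pick
$y\in x_VV\cap C_S$. Since $R\partial b_V=c_V$, we have
\[
(\partial b_V)_S(y)=z_Su_V(y)=z_S .
\]
Lemma \ref{lem:equi} now gives $\lim_V(\partial b_V)_S(x_V)=z_S$. In other
words, $z$ is the limit of the coboundaries $\partial(b_V(x_V)|_\Sigma)$.
The coboundaries form a finite dimensional space, so $z$ is one of them.
Hence $\Sigma$ is acyclic.
\end{proof}

\section{Applications and Examples}

\subsection{Euclidean groups}
In $\R^d$ the criterion can be stated without choosing cells. Let $B(x,r)$
denote the closed ball. We use the nerve theorem: a finite union of compact
convex sets is homotopy equivalent to the nerve of the family, naturally
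with respect to inclusions of families \cite{bkrr}.

\begin{corollary}\label{cor:euclid}
A closed ideal of $\Lp^1(\R^d)\cong\A(\R^d)$ is complemented if and only if
it equals $\I(E)$ for a set $E\in\Omega_c(\R^d)$ with the following
property. For every $\eps>0$ there is $\delta\in(0,\eps)$ such that the
maps
\[
\tilde H_k(E\cap B(x,\delta);\mathbb Q)\to
\tilde H_k(E\cap B(x,\eps);\mathbb Q)
\]
induced by inclusion are zero, for all $x\in\R^d$ and all $k\geq0$.
\end{corollary}

\begin{proof}
Write $E=C_1\cup\dots\cup C_n$. Each cell is a union of parallel affine
subspaces, at mutual distances at least some $\rho>0$. For $r<\rho/2$ the
sets $C_i\cap B(x,r)$ are therefore convex. So $E\cap B(x,r)$ is homotopy
equivalent to the nerve $N(x,r)$ at scale $B(0,r)$. It is enough to
consider $\eps<\rho/2$.

Suppose that all limit nerves are acyclic. Choose
$\eps=r_1>\dots>r_{2^n+1}=\delta$ so that Lemma \ref{lem:gap} holds for
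each consecutive pair. For each $x$, two consecutive nerves $N(x,r_l)$
coincide, and so are acyclic. The map in question factors through the
homology of that nerve, and is zero.

Suppose instead that some limit nerve $\Sigma$ is not acyclic. For small
$\eps$ and every $\delta<\eps$ there is $x$ with
$N(x,\delta)=N(x,\eps)=\Sigma$. The maps in question are then isomorphisms,
and one of them is non-zero. Corollary \ref{cor:main} completes the proof.
\end{proof}

\subsection{Prescribed obstructions}
Every finite complex can be made to govern the answer. In $\R^d$ put
\[
C_i=\{x:x_i\in\Z\}\quad(1\leq i\leq d),\qquad
C_{d+1}=\{x:x_1+\dots+x_d\in\sqrt2\,\Z\}.
\]

\begin{proposition}\label{prop:universal}
Let $\Delta$ be a complex on $[d+1]$ which has at least one vertex and does
not contain $[d+1]$. Let $E_\Delta$ be the union of the closed subgroups
$C_{[d+1]\setminus F}$, where $F$ runs over the maximal members of
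$\Delta$. Then $\I(E_\Delta)$ is complemented in $\A(\R^d)$ if and only if
$\Delta$ is acyclic.
\end{proposition}

\begin{proof}
Any $d$ of the linear forms defining $C_1,\dots,C_{d+1}$ are independent.
So a limit nerve of these cells is either a simplex or the family of all
proper subsets of $[d+1]$. The second case occurs along
$x_k=(m_k,0,\dots,0)$, where the $m_k$ are non-zero integers with
$\mathrm{dist}(m_k,\sqrt2\,\Z)\to0$.

The intersection of the cells $C_{[d+1]\setminus F}$, for $F$ in a family
$\mathcal F$, is $C_{[d+1]\setminus\bigcap\mathcal F}$. A sequence which
defines a limit nerve for these cells has a subsequence which defines one
for $C_1,\dots,C_{d+1}$. In the first case above, the limit nerve for
$E_\Delta$ is a simplex. In the second, it consists of the families
$\mathcal F$ with $\bigcap\mathcal F\neq\varnothing$. This is the nerve of
the cover of $\Delta$ by its maximal faces, and has the homotopy type of
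$\Delta$. Now apply Theorem \ref{theo:main}.
\end{proof}

If $\Delta$ is the boundary of a simplex, then
$E_\Delta=C_1\cup\dots\cup C_{d+1}$, and the only obstruction lies in
degree $d-1$. Every union of fewer of the $C_i$ gives a complemented ideal.For $d\leq2$, examples of this type appear in
\cite{rosenthal,amr,alspach}. If $\Delta$ is the six-vertex triangulation
of the real projective plane, we obtain a complemented ideal of
$\Lp^1(\R^5)$ whose hull is not uniformly locally simply connected. Thus
rational acyclicity cannot be replaced by contractibility.

\subsection{The 1-Segal Fourier algebra}
Let $H$ be a closed non-open subgroup of $G$. Forrest, Spronk and Wood
\cite[Theo.\ 3.2]{fsw} showed that restriction is a complete quotient map
from the Segal algebra $\SA(G)=\A(G)\cap\Lp^1(G)$ onto $\A(H)$. On $\A(G)$
the restriction map always splits, by Theorem \ref{theo:extension}. On the
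Segal algebra it need not.

\begin{proposition}
The restriction map $\SA(G)\to\A(H)$ has a bounded linear right inverse if
and only if $H$ is compact.
\end{proposition}

\begin{proof}
If $H$ is compact, multiply the extension operator of Theorem
\ref{theo:extension} by a compactly supported element of $\A(G)$ which
equals $1$ on $H$.

Suppose that $H$ is not compact and that $\sigma$ is a bounded right
inverse. Take $U\in\fU$, a unit vector $\xi\in\Lp^2(H)$ supported in
$U\cap H$, and $h_k\in H$ such that the sets $h_kU$ are disjoint. Put
$u_k=\langle\lambda_H(\cdot)\xi|\lambda_H(h_k)\xi\rangle$. These functions
form a relatively weakly compact set. They satisfy $u_k(h_k)=1$, and
$\|\sum_{k\leq N}\pm u_k\|_\A\leq\sqrt N$ for all choices of signs. By
Lemma \ref{lem:equi} there is $V\subseteq U$ in $\fU$ with
$|\sigma u_k|\geq\frac12$ on $h_kV$ for all $k$. Averaging over the signs
gives
\[
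\|\sigma\|\sqrt N\geq
\mathbb E\,\Bigl\|\sum_{k\leq N}\pm\sigma u_k\Bigr\|_{\Lp^1}
\geq\sum_{k\leq N}\int_{h_kV}|\sigma u_k|\,dm\geq\frac{N\,m(V)}{2},
\]
which fails for large $N$.
\end{proof}

\subsection{The hypotheses}
Small invariant neighbourhoods are needed in Theorem \ref{theo:main}. The
Fourier algebra of the $ax+b$ group has the Radon--Nikod\'ym property,
while that of its translation subgroup $H$ does not. Hence $\I(H)$ is not
complemented; see \cite{forrest92}. Amenability is needed in Corollary
\ref{cor:main}, since Leinert sets in free groups give completely
complemented ideals with hulls outside the coset ring. Finally, the word
``completely'' cannot be dropped from that corollary for non-abelian
groups.

\begin{proposition}
There is a discrete amenable group $G$ for which $\A(G)$ has a complemented
closed ideal with no bounded approximate identity.
\end{proposition}

\begin{proof}
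Let $\gamma_1,\gamma_2,\dots$ be anticommuting self-adjoint unitaries, and
let $G$ be the discrete group generated by them and $z=-1$. It is locally
finite, hence amenable. Put $p=(1-\lambda(z))/2$. For finitely supported
real $t$ we have $(\sum_it_i\lambda(\gamma_i)p)^2=\|t\|_2^2\,p$. So for
complex $t$ we have $\|\sum_it_i\lambda(\gamma_i)p\|\leq\sqrt2\|t\|_2$. By
duality,
\[
Pu=\sum_i\bigl(u(\gamma_i)-u(z\gamma_i)\bigr)1_{\{\gamma_i\}}
\]
satisfies $\|Pu\|_\A\leq\|Pu\|_2\leq2\sqrt2\|u\|_\A$. Thus $P$ is a bounded
projection onto the ideal of functions supported on
$\{\gamma_1,\gamma_2,\dots\}$. The same inequalities show that this ideal is
isomorphic to $\ell^2$ with pointwise multiplication, which has no bounded
approximate identity.
\end{proof}

Our results leave open the case of amenable groups without small invariant
neighbourhoods. There the $ax+b$ example shows that a single subgroup can
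already be an obstruction. {\it If $G$ is amenable and every $\I(C_S)$,
$S\neq\varnothing$, is completely complemented, is there a condition on
nerves which decides whether $\I(C_1\cup\dots\cup C_n)$ is?}

\end{document}
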